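\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cF}{{\cal F}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\QM}{\operatorname{QM}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
{\bf\large LOCAL INDICATORS AND RESOLUTION OF\\[2mm]
PLURISUBHARMONIC SINGULARITIES\\[2mm]
AT THE CRITICAL EXPONENT}
\end{center}
\begin{center}
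Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip1cm

{\small {\sc Abstract.} - We prove a substitute for Hironaka's theorem for
plurisubharmonic functions with an isolated singularity, and for
quasi-plurisubharmonic functions on projective manifolds. All the valuations
computing an integrability exponent are indices at finitely many points of
one modification. The single-model conjecture of Xu and Zhuang follows for
graded sequences of primary ideals and of base ideals. It fails for general
sequences.}

\vskip0.5cm

\section{Introduction}

We begin with the notions on which the statement depends.

\medskip
$a)$. Let $\vp$ be plurisubharmonic near $0\in\Cn$\def\Cn{\C^n}. Its index in a direction
$a=(a_k>0)$ is
$$
n(\vp,0,a)=-\lim_{t\to\infty}t^{-1}\sup\{\vp(z):\ |z_k|\le e^{-ta_k}\}.
$$
Lelong and Rashkovskii \cite{LR} assembled these numbers into the local
indicator $\Psi_{\vp,0}(y)=-n(\vp,0,-\log|y_k|)$. An indicator sees a
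singularity through one system of coordinates, and one would like to know
how many systems are needed.

Applied to $\log|f|$, the index is a valuation. The valuations obtained in
this way from coordinates on modifications are called quasi-monomial. They
are dense in a much larger space of valuations $v$. Each $v$ has a log
discrepancy $A(v)$, and if $A(v)<\infty$ there is a number $v(\vp)$ which
extends the index \cite{FJ1}, \cite{BFJ}.

\medskip
$b)$. These numbers govern integrability. For a nonzero ideal $\fq$, the
supremum of the $c$ for which $|\fq|^2e^{-2c\vp}$ is integrable equals
$\inf_v\,(A(v)+v(\fq))/v(\vp)$, see \cite{BFJ}, \cite{JM2}. Normalize this
exponent to be $1$. Then
$$
\Phi(v)=A(v)+v(\fq)-v(\vp)\ge0,
$$
and we call $v$ {\it critical} if $\Phi(v)=0$. The same definitions apply to
a graded sequence of ideals $\fa_\bullet$, with
$v(\fa_\bullet)=\lim v(\fa_m)/m$ in place of $v(\vp)$.

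\medskip
$c)$. A modification $Y$ with a simple normal crossing divisor $E$ carries
a finite union $\QM(Y,E)$ of cones of indices, called its skeleton. The log
discrepancy $A_{Y,E}(v)\ge0$ of the pair vanishes exactly on the skeleton.
If $\vp$ has algebraic singularities, Hironaka's theorem gives a pair with
$\Phi\ge A_{Y,E}$, so the critical valuations lie in $\QM(Y,E)$. A general
$\vp$ has no resolution. Demailly's approximation \cite{D} gives, for each
$\eps>0$, a pair with
\begin{equation}
\Phi\ge A_{Y,E}-\eps A,
\label{eq:dem}
\end{equation}
but the error term prevents one from locating any critical valuation.

\medskip
$d)$. Jonsson and Musta\c t\u a \cite{JM1} conjectured that critical
valuations are quasi-monomial. They proved this in dimension two, following
Favre and Jonsson \cite{FJ2}. For $\fq=\cO$, Xu \cite{X} proved in all
dimensions that at least one critical valuation of a graded sequence is
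quasi-monomial; see \cite{BGZ} for later work. Xu and Zhuang
\cite[item 42]{XZ} formulated a stronger conjecture: a single skeleton
should contain all the valuations computing a log canonical threshold.

\medskip
Our main result (Theorem \ref{th:main}) is that for every $\eps>0$ there is
a pair $(Y,E)$ with
\begin{equation}
\Phi\ge(1-\eps)\,A_{Y,E}.
\label{eq:intro}
\end{equation}
Thus the error in (\ref{eq:dem}) can be made to vanish on the skeleton. The
result holds for every $\fq$ and for all singularities of bounded degree.
This class includes plurisubharmonic germs that are locally bounded outside a
point, quasi-plurisubharmonic functions on projective manifolds, graded
sequences of $\fm$-primary ideals, and base ideals of graded linear series.

For such sequences, the conjecture of Xu and Zhuang follows on all klt pairs
(Corollary \ref{cor:xz}). For such functions, the critical valuations form
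finitely many convex cones, which can be read off from finitely many local
indicators on $Y$. Moreover, given $p<\infty$, one can choose $Y$ so that the
density of $|\fq|^2e^{-2\vp}dV$ with respect to a logarithmic volume form is
in $L^p$, up to an arbitrarily small power of the equation of $E$
(Theorem \ref{th:psh}). This is an analogue, at the critical exponent itself,
of the openness theorems of Berndtsson \cite{Be} and Guan and Zhou \cite{GZ}.
Some bound on the degree is necessary: we give a graded sequence and a
plurisubharmonic germ in $\C^3$ whose critical valuations lie in no single
skeleton.

Section 2 introduces the singularities of bounded degree. They are
essentially the homogeneous plurisubharmonic functions of Boucksom and
Jonsson \cite{BJ}, and Proposition \ref{pr:weight} is a variant of known
approximation results. In Section 3 we show that each critical valuation,
taken by itself, is quasi-monomial. The argument combines an auxiliary
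function with an $L^2$ estimate, in the manner of Bombieri \cite{Bo}.
Uniformity comes from Section 4, where a neighbourhood of an index is reduced
to a variety of smaller dimension. There we use Diophantine approximation of
the weights, a device employed for valuations by Li and Xu \cite{LX}, and an
algebraic form of Kiselman's partial Legendre transformation \cite{K}. The
induction is carried out in Section 5.

\section{Valuations, logarithmic forms and weights}

Let $X$ be a smooth complex projective variety of dimension $n$. By a
valuation we mean a real valuation of $\C(X)$ that is trivial on $\C$.
Valuations carry the topology of pointwise convergence. The value of $v$ on a
nonzero ideal, a divisor or a section of a line bundle is continuous in $v$.
The valuations $t\ord_F$, with $t>0$ and $F$ a prime divisor over $X$, are
called divisorial.

A {\it model} $(Y,E)$ consists of a birational morphism $\pi:Y\to X$, with
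$Y$ smooth and projective, and a reduced simple normal crossing divisor $E$
outside which $\pi$ is an isomorphism onto its image. The skeleton $\QM(Y,E)$
consists of the valuations that are monomial in the equations of the
components of $E$ at the generic point of a stratum. Put
$$
A(v)=A_X(v)=\sup_{(Y,E)}v(K_{Y/X}+E),\qquad
A_{Y,E}(v)=A(v)-v(K_{Y/X}+E),
$$
and $\cV=\{v:A(v)<\infty\}$. We use the following facts from
\cite[\S\S3--5]{JM1}.

\begin{enumerate}
\item[(i)] One has $A_X(v)=A_Y(v)+v(K_{Y/X})$, and $A$ is the usual log
discrepancy on divisorial valuations. Moreover, $A_{Y,E}(v)=0$ if and only if
$v\in\QM(Y,E)$.
\item[(ii)] Each $v\in\cV$ is a limit of divisorial valuations whose log
discrepancies tend to $A(v)$.
\item[(iii)] A valuation $v$ is quasi-monomial if and only if the graded
domain $\gr_v=\bigoplus_a\{v\ge a\}/\{v>a\}$ of $\C(X)$ has transcendence
degree $n$ over $\C$. In that case it is monomial on some model with positive
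weights that are linearly independent over $\Q$.
\end{enumerate}

Every nonzero ideal has positive log canonical threshold, so
$v(\fa)\le C_\fa A(v)$. Since $A$ is lower semicontinuous, Tychonoff's
theorem shows that the sets $\{A\le C\}$ are compact.

For a nonzero rational $n$-form $\omega$ put
$v(\omega)=A(v)+v(\dv\omega)$. By (i), this number does not change when $X$
is replaced by a model. A {\it logarithmic form} is a nonzero form
$\eta=d\log g_1\wedge\dots\wedge d\log g_n$ with $g_i\in\C(X)^*$.

\begin{prop}
\begin{enumerate}
\item[a)] If $g_1,\dots,g_n$ are invertible on $Y\setminus E$, then
$v(\eta)\ge A_{Y,E}(v)$ on $\cV$. In particular, $v(\eta)\ge0$ for every
logarithmic form.
\item[b)] For each model there is a finite set $\cL$ of logarithmic forms
with $\min_{\eta\in\cL}v(\eta)\le A_{Y,E}(v)$ on $\cV$.
\end{enumerate}
\label{pr:log}
\end{prop}

{\it Proof.} In $a)$ the form $\eta$ is a holomorphic section of $K_Y+E$, so
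$v(\eta)\ge A_Y(v)-v(E)=A_{Y,E}(v)$. For $b)$, take coordinates at a point of
$Y$ in which $E=\{y_1\cdots y_s=0\}$. Put $g_i=y_i$ for $i\le s$ and
$g_i=1+y_i$ for $i>s$. Then $\eta$ generates $K_Y+E$ on a Zariski
neighbourhood, and $v(\eta)=A_{Y,E}(v)$ for the valuations centered there.
Finitely many such neighbourhoods cover $Y$.

\medskip
{\bf Definition.} Let $L$ be a very ample line bundle. An {\it algebraic
weight of degree $L$} is a function $v\mapsto v(\fa)/p$ on $\cV$, where
$\fa\ne0$ is an ideal and $\fa\otimes L^p$ is globally generated. A {\it
weight} is a function $u=\liminf_ju_j$, where the $u_j$ are algebraic weights
of a common degree.

\medskip
The degree $L$ may be replaced by any $L'$ such that $L'\otimes L^{-1}$ is
globally generated. Hence a weight on $X$ is also a weight on every model.

Let $X^\circ\subset\C^N$ be an affine open subset of $X$ on which $L$ is
trivial. The section ring of $L$ is finitely generated, so $\fa$ is generated
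on $X^\circ$ by polynomials of degree at most $Cp$, with $C$ independent of
$\fa$ and $p$. Conversely, ideals $\fa_j$ on $X^\circ$ generated by
polynomials of degree at most $Cp_j$ extend to $X$ in such a way that the
$v(\fa_j)/p_j$ are algebraic weights of a common degree.

\begin{prop} Let $u$ be a weight.
\begin{enumerate}
\item[a)] There are algebraic weights $u^{(m)}$, $m\ge1$, of a common degree
such that $u-A/m\le u^{(m)}\le u$. In particular, $u$ is finite, homogeneous
and continuous on each set $\{A\le C\}$.
\item[b)] Suppose that $u(v)\le A(v)+v(\fq)$ for the divisorial valuations
centered on a nonempty Zariski open set $X^\circ$. Let $I$ be the ideal of
$X\setminus X^\circ$. Then there is $N$ such that
$u(v)\le A(v)+v(\fq I^N)$ on $\cV$.
\end{enumerate}
\label{pr:weight}
\end{prop}

{\it Proof.} Write $u_j(v)=v(\fa_j)/p_j$ and consider the multiplier ideals
$\cJ_{m,j}=\cJ(\fa_j^{m/p_j})$. They satisfy
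$$
mu_j(v)-A(v)\le v(\cJ_{m,j})\le mu_j(v).
$$
The first inequality follows from the definition and (ii), and the second
from subadditivity \cite{DEL}. By Nadel's vanishing theorem there is $k$,
independent of $m$ and $j$, such that $\cJ_{m,j}\otimes L^{m+k}$ is generated
by its space of sections $V_{m,j}$ \cite[\S9.4]{La}.

The subspaces $\sum_{j\ge i}V_{m,j}$ of $H^0(X,L^{m+k})$ decrease with $i$,
so they equal a fixed space $V_m$ for large $i$. Therefore
$v(V_m)=\liminf_jv(\cJ_{m,j})$, and $u^{(m)}(v)=v(V_m)/m$ satisfies $a)$,
with degree $L^{k+1}$.

For $b)$, repeat the construction with $m=1$ for the sequence
$u_j=(1-1/j)u^{(j)}$, which tends to $u$. We have $u_j(v)<A(v)+v(\fq)$ for
divisorial $v$ centered on $X^\circ$, so $\fq\subset\cJ_{1,j}$ on $X^\circ$.
Hence the ideal generated by $V_1$ contains $\fq$ on $X^\circ$, and it
contains some $\fq I^N$ on $X$. Thus
$v(\fq I^N)\ge v(V_1)\ge u(v)-A(v)$.

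\section{Critical valuations and $L^2$ extension}

We need Ohsawa's form \cite{O} of the Ohsawa--Takegoshi theorem. Let $W$ be a
Stein manifold of dimension $n$, let $\Psi$ be plurisubharmonic on $W$, and
let $s:W\to\C^d$ be holomorphic with $0$ as a regular value. For each
holomorphic $(n-d)$-form $\sigma$ on $\{s=0\}$ for which the right hand side
below is finite, there is a holomorphic $n$-form $F$ on $W$, equal to
$\sigma\wedge ds_1\wedge\dots\wedge ds_d$ at the points of $\{s=0\}$, with
\begin{equation}
\int_W\frac{|F|^2e^{-2\Psi}}{(1+|s|^2)^{d+1}}\le
C\int_{\{s=0\}}|\sigma|^2e^{-2\Psi}.
\label{eq:OT}
\end{equation}
The constant depends only on the dimensions.

We also use the lemma on generalized Wronskians (see \cite{R}). If $k$
holomorphic functions on a domain in $\C^d$ are linearly independent, then so
are their jets of order $k-1$ at every point outside a proper analytic subset.

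\begin{prop}
Let $u$ be a weight such that $u(w)\le A(w)+w(\fq)$ for all $w\in\cV$. If
equality holds at $v\in\cV$, then $v$ is quasi-monomial.
\label{pr:qm}
\end{prop}

{\it Proof.} We may assume that $v$ is nontrivial. Denote by $\bar f$ the
class of $f\in\C(X)^*$ in $\gr_v$. Choose $x_1,\dots,x_d$ whose classes form
a transcendence basis of $\gr_v$, and suppose that $d<n$. For a real
parameter $t\to+\infty$ write
$$
f_t=e^{tv(f)}f.
$$
The constants $C$ below do not depend on $t$.

\medskip
{\it Step 1. The hypothesis in integral form.} Take $L$ so ample that the
$u^{(m)}$ have degree $L$ and $K_X\otimes L\otimes\fq$ is globally generated.
Choose a section $\tilde\omega$ of this sheaf with
$v(\dv\tilde\omega)=v(\fq)$, and a section $s_0$ of $L$ with $v(s_0)=0$. The
rational form $\omega=\tilde\omega/s_0$ satisfies
$$
\lambda:=v(\omega)=A(v)+v(\fq)=u(v).
$$
Let $W$ be an affine open subset of $X$ on which $s_0$ and $\omega$ have no
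zeros and the $x_i$ are regular. Embed $W$ in an affine space with
coordinates $z$, and let $R_m$ be the space of restrictions of polynomials of
degree at most $m$. After adding coordinates, we may assume that $x_i\in R_1$
and $H^0(X,L^p)/s_0^p\subset R_p$ for all $p$.

The algebraic weight $(1-1/j)u^{(j)}$ is strictly less than
$A(w)+w(\dv\tilde\omega)$ at every divisorial $w$, and its value at $v$ tends
to $\lambda$. By the integrability criterion on a log resolution, for each
$\eps>0$ there are $p$ and finitely many $h_i\in R_p$ such that
\begin{equation}
v(h_i)\ge p(\lambda-\eps),\qquad
\int_W|\omega|^2\,(\max_i|h_i|)^{-2/p}<\infty.
\label{eq:hyp}
\end{equation}

\medskip
{\it Step 2. Choice of the constants.} The holomorphic functions $h$ on $W$
with
\begin{equation}
\int_W|h\omega|^2(1+|z|)^{-2(d+4)}<\infty
\label{eq:growth}
\end{equation}
have poles of bounded order along $X\setminus W$, so they all lie in one
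space $R_N$. Put $k=\dim R_N$ and $\nu=k+d$. The dimension of $R_M$ grows
like $M^n$, and $d<n$. We may therefore fix $M\ge\max(N,1)$ with
\begin{equation}
l:=\dim R_M>\binom{\nu M+d-1}{d}.
\label{eq:count}
\end{equation}
Choose a basis $f_1,\dots,f_l$ of $R_M$ whose classes $\bar f_j$ are linearly
independent and whose first $k$ elements span $R_N$.

Let $Z\subset\C^d\times\C^l$ be the spectrum of $\C[\bar x,\bar f]$. It is
irreducible of dimension $d$ and generically finite over $\C^d$. Its ideal is
homogeneous for the degrees $v(x_i)$, $v(f_j)$. Fix homogeneous generators
$P_i$ of this ideal. Include among them, for each $j$, a nonzero relation
between $\bar x$ and $\bar f_j$ alone. There are $\gamma>0$ and $m_0\ge1$
such that the functions $p_i=P_i(x,f)$ satisfy
$$
p_i\in R_{m_0},\qquad v(p_i)\ge\deg P_i+\gamma.
$$
Put
$$
\theta=\frac{\gamma}{2m_0},\qquad \tau=\frac{\theta}{\nu M},\qquad
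r=e^{-\tau t},\qquad \eps=\frac{\tau}{2},
$$
and only now choose the $h_i$ of (\ref{eq:hyp}) for this $\eps$.

Let $\cF$ consist of the pairs $(1,1)$, $(x_i,1)$, $(f_j,M)$, $(h_i,p)$, and
$(p_i,m_0)$ with $p_i\ne0$. The function
$$
\vp_t=\max_{(f,m)\in\cF}\ \frac1m\log|f_t|
$$
is continuous, nonnegative and plurisubharmonic on $W$. For fixed $t$ it is
at most $\log(1+|z|)+O(1)$. Write $x_t=(x_{i,t})$ and ${\bf f}_t=(f_{j,t})$.
By construction,
\begin{equation}
|P_i(x_t,{\bf f}_t)|\le e^{-\gamma t+m_0\vp_t},\qquad
\int_W|\omega|^2e^{-2\vp_t}\le Ce^{-2(\lambda-\eps)t}.
\label{eq:two}
\end{equation}

\medskip
{\it Step 3. A moving chart.} Take a model $(Y,E)$ such that
$Y\setminus E\subset W$ and the functions of $\cF$ are invertible outside
$E$. Let $T$ be the center of $v$ on $Y$. At a general point of $T$ choose
coordinates $y$ such that $T=\{y_1=\dots=y_s=0\}$ and the components of $E$
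through this point are among the $\{y_i=0\}$, $i\le s$. Put
$\alpha_i=v(y_i)>0$ for $i\le s$. Each $f$ in $\cF$ has the form $e_fy^a$
with $e_f$ a unit, and $v(f)=\la a,\alpha\ra$. Similarly, $\omega$ is a unit
times
$$
y^b\,\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_s}{y_s}\wedge
dy_{s+1}\wedge\dots\wedge dy_n,
$$
and $\la b,\alpha\ra\le\lambda$ by Proposition \ref{pr:log}.

For $\zeta$ in a small ball on which $\zeta_1\cdots\zeta_s\neq0$, put
$$
\Gamma_t(\zeta)=(e^{-t\alpha_1}\zeta_1,\dots,e^{-t\alpha_s}\zeta_s,
\zeta_{s+1},\dots,\zeta_n)\in W.
$$
Then $f_t\circ\Gamma_t$ converges uniformly to $\hat f=e_f|_T\,\zeta^a$. In
particular, $\vp_t\circ\Gamma_t\le C$. The homomorphism
$\C(T)[\zeta_1^{\pm1},\dots,\zeta_s^{\pm1}]\to\gr_v$ given by
$\zeta_i\mapsto\bar y_i$ takes $\hat f$ to $\bar f$. So every relation among
the $\hat x_i,\hat f_j$ holds among the $\bar x_i,\bar f_j$. The converse
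follows from (\ref{eq:two}). Thus $(\hat x,\hat f)$ maps the ball to a
Zariski dense subset of $Z$.

Choose a general point $\zeta^0$ of the ball and put $c^0=\hat x(\zeta^0)$.
Then $\hat x$ is a submersion at $\zeta^0$. Near the image of $\zeta^0$, the
variety $Z$ is the graph of a holomorphic map $\rho=(\rho_1,\dots,\rho_l)$
defined near $c^0$. The $\rho_j$ are linearly independent, and we may assume
that the jets of order $k-1$ of $\rho_1,\dots,\rho_k$ at $c^0$ are linearly
independent.

Complete $x_t\circ\Gamma_t$ to a coordinate system near $\zeta^0$ by $n-d$ of
the $\zeta_i$. These systems converge as $t\to\infty$. After this change of
variables we obtain injective holomorphic maps
$\Gamma_t:\Delta\times\Delta'\to W$, where $\Delta$ is a fixed ball about
$c^0$ and $\Delta'\subset\C^{n-d}$ is a fixed ball. At the point
$\Gamma_t(\xi,\xi')$,
\begin{equation}
x_t=\xi,\qquad f_{j,t}=\rho_j(\xi)+O(e^{-\gamma t}),\qquad \vp_t\le C,
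\label{eq:chart}
\end{equation}
and $\Gamma_t^*|\omega|^2\ge C^{-1}e^{-2\lambda t}\,dV$. The second relation
in (\ref{eq:chart}) follows from (\ref{eq:two}), because the equations of the
graph are holomorphic combinations of the $P_i$.

\medskip
{\it Step 4. The auxiliary function.} By (\ref{eq:count}) there is a nonzero
linear form $g$ on $\C^l$ such that $g\circ\rho$ vanishes to order at least
$\nu M$ at $c^0$. It does not vanish identically on $Z$. Choose a closed ball
$U\subset\Delta$ of positive radius such that $g$ has no zero on the part of
$Z$ over $U$. We also require that the leading coefficients of the relations
between $\bar x$ and the single $\bar f_j$ have no zero on $U$.

Put $G_t=g({\bf f}_t)$. We claim that for large $t$,
\begin{equation}
|G_t|\ge C^{-1}\quad\mbox{wherever } x_t\in U \mbox{ and }\vp_t\le\theta t.
\label{eq:lower}
\end{equation}
On this set $|P_i(x_t,{\bf f}_t)|\le e^{-\gamma t/2}$ by (\ref{eq:two}). The
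relations involving a single $\bar f_j$ then show that ${\bf f}_t$ is bounded
there. So every limit point of $(x_t,{\bf f}_t)$ as $t\to\infty$ is a point
of $Z$ over $U$, and the claim follows.

Consider the plurisubharmonic function
$$
\Psi_t=2\vp_t+\log\max\{|G_t|^{1/M},\,r^\nu\}\le3\vp_t+C.
$$
On $x_t^{-1}(U)$ we have $\Psi_t\ge\vp_t-C$. Where $\vp_t\le\theta t$ this
follows from (\ref{eq:lower}), and elsewhere from $r^\nu\ge e^{-\theta t}$.
By (\ref{eq:two}), Fubini's theorem and Sard's theorem, there is a regular
value $c_t\in U$ of $x_t$ such that
$$
\int_{\{x_t=c_t\}}\Big|\frac{\omega}{dx_{1,t}\wedge\dots\wedge dx_{d,t}}
\Big|^2e^{-2\Psi_t}\le Ce^{-2(\lambda-\eps)t}.
$$
Apply (\ref{eq:OT}) with $s=x_t-c_t$, and note that
$1+|s|^2\le Ce^{2\vp_t}$. We get a holomorphic function $H_t$ on $W$, equal
to $1$ on $\{x_t=c_t\}$, with
\begin{equation}
\int_W|H_t\,\omega|^2e^{-2\Psi_t-2(d+1)\vp_t}\le Ce^{-2(\lambda-\eps)t}.
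\label{eq:ext}
\end{equation}

\medskip
{\it Step 5. The contradiction.} The function $H_t$ satisfies
(\ref{eq:growth}). Hence $H_t=\sum_{j\le k}b_{j,t}f_{j,t}$ with constant
coefficients. It equals $1$ at the points $\Gamma_t(c_t,\xi')$, so
(\ref{eq:chart}) gives $|b_t|\ge C^{-1}$.

Let $B_r=\{|\xi-c^0|<r\}\times\Delta'$. Since $e^{-\gamma t}\le r^{\nu M}$,
we have $|G_t|\le Cr^{\nu M}$ on $\Gamma_t(B_r)$. Thus
$\Psi_t\le\nu\log r+C$ there, and (\ref{eq:ext}) yields
$$
\int_{B_r}|H_t\circ\Gamma_t|^2\,dV\le Cr^{2\nu}e^{2\eps t}.
$$
On the other hand, $\sum_{j\le k}b_{j,t}\rho_j$ has a Taylor coefficient at
$c^0$ of order less than $k$ and of modulus at least $C^{-1}|b_t|$. Monomials
are orthogonal on balls, and the error $O(|b_t|e^{-\gamma t})$ from
(\ref{eq:chart}) is $o(|b_t|r^{k-1})$. The same integral is therefore at
least
$$
C^{-1}r^{2(d+k-1)}=C^{-1}r^{2\nu-2}.
$$
So $e^{2\tau t}\le Ce^{\tau t}$ for all large $t$, which is impossible. Hence
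$d=n$, and $v$ is quasi-monomial by (iii).

\section{Circled valuations near an index}

Let $u$ be a weight and $v_0$ a nontrivial quasi-monomial valuation. By
(iii), after replacing $X$ with a model, $v_0$ is monomial along a smooth
stratum $S$ of codimension $r\ge1$, with weights $\alpha_1,\dots,\alpha_r>0$
that are linearly independent over $\Q$. Every valuation close to $v_0$ is
centered on $S$.

We cover $S$ by finitely many affine open sets $X^\circ\subset X$ with
\'etale coordinates $(x,y):X^\circ\to\C^{n-r}\times\C^r$. Here the $y_i$ are
equations of the divisors defining $v_0$, and
$S^\circ=S\cap X^\circ=\{y=0\}$. We take $X^\circ$ so small that the line
bundles in use are trivial on it. In this section one such chart is fixed.

To obtain a projection onto $S^\circ$, form the fibre product of $X^\circ$
and $S^\circ$ over $\C^{n-r}$. In it, the set $\{y=0\}$ is the disjoint union
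of the diagonal copy of $S^\circ$ and a closed set. Let $X'$ be an
irreducible affine neighbourhood of the diagonal which misses this closed
set. Both maps $X'\to X^\circ$ and $X'\to S^\circ\times\C^r$ are \'etale, and
they are isomorphisms over $S^\circ$. Each $f\in\cO(X')$ has an expansion
$$
f=\sum_\beta f_\beta\,y^\beta,\qquad
f_\beta=\frac1{\beta!}\,\partial_y^\beta f|_{S^\circ}\in\cO(S^\circ)
\subset\cO(X'),
$$
which converges in the $(y)$-adic topology.

Let $w$ be a valuation of $\C(S)$ centered on $S^\circ$, either divisorial or
trivial (we then write $w=0$). For $\xi\in\R^r_{>0}$ define the {\it circled
valuation}
$$
[w,\xi](f)=\min_\beta\,\big(w(f_\beta)+\la\beta,\xi\ra\big).
$$
It is monomial on $X'\times_{S^\circ}S_1$, for a model $S_1$ of $S^\circ$ on
which $w$ appears. Log discrepancies are invariant under \'etale maps, so
\begin{equation}
A([w,\xi])=A_S(w)+|\xi|,\qquad |\xi|=\xi_1+\dots+\xi_r.
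\label{eq:Acirc}
\end{equation}
We write $u[w,\xi]$ for the value of $u$ on its restriction to $\C(X)$. Note
that $v_0=[0,\alpha]$. The function $\xi\mapsto u[0,\xi]$ is concave and
homogeneous. Up to sign, it is the convex image of the indicator of $u$
along $S$.

A divisorial valuation $v$ of $\C(X)$ centered on $S^\circ$ has a unique
extension to $\C(X')$ centered on $S^\circ$. The extension is divisorial and
has the same log discrepancy, and we denote it by $v$ as well. Its
restriction $w$ to $\C(S)$ is divisorial or trivial, by Abhyankar's
inequality. Put
$$
\xi_i=v(y_i),\qquad \delta(v)=A(v)-A_S(w)-|\xi|.
$$
Each element of $\cO(X')$ is congruent to an element of $\cO(X^\circ)$ modulo
any given power of $(y)$. Hence, if $v\to v_0$ on $\C(X)$, then $v\to v_0$ on
$\C(X')$. In particular $w\to0$ and $\xi\to\alpha$.

\begin{prop}
Let $v$ be divisorial and centered on $S^\circ$.
\begin{enumerate}
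\item[a)] One has $\delta(v)\ge0$. For each nonzero rational form $\eta$ of
top degree on $S$,
$$
v(\eta\wedge d\log y_1\wedge\dots\wedge d\log y_r)=w(\eta)+\delta(v).
$$
\item[b)] Let $\eps>0$. If $A(v)\le1$ and $v$ is close enough to $v_0$, then
\begin{equation}
u(v)\le u[w,\xi]+\eps\,\delta(v).
\label{eq:circ}
\end{equation}
\end{enumerate}
\label{pr:circ}
\end{prop}

{\it Proof.} The forms $dx$ and $dx\wedge dy$ generate the canonical bundles
of $S^\circ$ and $X'$. This gives the identity in $a)$. There is a
logarithmic form $\eta$ on $S$ with $w(\eta)=0$: use coordinates at the
generic point of the divisor defining $w$, or any logarithmic form if $w=0$.
Then $\delta(v)\ge0$ by Proposition \ref{pr:log}.

Keep this $\eta$, and put $D_i=y_i\,\partial/\partial y_i$. Replacing
$d\log y_i$ by $d\log f$ in the form of $a)$ multiplies it by $D_if/f$. The
result is zero or logarithmic. Therefore
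\begin{equation}
v(D_if)\ge v(f)-\delta(v)\qquad\mbox{for all } f\in\C(X').
\label{eq:der}
\end{equation}

Let $e_1,\dots,e_r\in\Z^r$ be linearly independent, and let $h>0$ be so small
that the vectors $\xi\pm he_i$ have positive entries. Given a nonzero
$f\in\cO(X')$, let $\Lambda$ be the finite set of exponents at which the
minimum defining $[w,\xi](f)$ is attained. Let $k_i$ be the oscillation of
$\la\cdot,e_i\ra$ on $\Lambda$. Testing the definition of $[w,\xi\pm he_i](f)$
on the two extreme exponents gives
\begin{equation}
hk_i\le2[w,\xi](f)-[w,\xi+he_i](f)-[w,\xi-he_i](f).
\label{eq:width}
\end{equation}

Fix $\beta^*\in\Lambda$. Let $P(\beta)$ be the product of the factors
$\la\beta,e_i\ra-j$, where $1\le i\le r$ and $j$ runs over the values of
$\la\cdot,e_i\ra$ on $\Lambda$ other than $\la\beta^*,e_i\ra$. Then
$\deg P\le\sum k_i$, and $\beta^*$ is the only point of $\Lambda$ where $P$
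does not vanish. So $P(D)f=\sum P(\beta)f_\beta y^\beta$ has exactly one term
of least $v$-value, and $v(P(D)f)=[w,\xi](f)$. Iterating (\ref{eq:der}), we
obtain
\begin{equation}
v(f)\le[w,\xi](f)+\delta(v)\sum_ik_i.
\label{eq:izumi}
\end{equation}

Apply (\ref{eq:width}) and (\ref{eq:izumi}) to a generator $f$ of the ideal
defining $u^{(m)}$, chosen so that $[w,\xi](f)$ is least. Letting
$m\to\infty$ gives $u(v)\le u[w,\xi]+\kappa(w,\xi)\,\delta(v)$, where
$$
\kappa(w,\xi)=\frac1h\sum_{i=1}^r
\big(2u[w,\xi]-u[w,\xi+he_i]-u[w,\xi-he_i]\big).
$$
Fix the $e_i$ and $h$, and let $v\to v_0$ with $A(v)\le1$. Then
$[w,\xi]\to[0,\alpha]$ and $[w,\xi\pm he_i]\to[0,\alpha\pm he_i]$. The log
discrepancies remain bounded, by $a)$ and (\ref{eq:Acirc}). By Proposition
\ref{pr:weight}, $\kappa(w,\xi)\to\kappa(0,\alpha)$. It remains to choose the
$e_i$ and $h$ so that $\kappa(0,\alpha)<\eps$.

Let $\ell>0$ be a Lipschitz constant for the concave function $u[0,\cdot]$
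near $\alpha$. Consider the integer vectors at distance less than
$\eps/(2r\ell)$ from the line $\R\alpha$. By Dirichlet's theorem they form an
unbounded set, so their linear span contains $\alpha$. This span is a
rational subspace, and the $\alpha_i$ are linearly independent over $\Q$.
Hence the span is $\R^r$, and we can choose the $e_i$ among these vectors.
Write $e_i=t_i\alpha+e_i'$ with $\|e_i'\|<\eps/(2r\ell)$. For small $h$,
homogeneity gives
$$
u[0,\alpha\pm he_i]\ge(1\pm ht_i)\,u[0,\alpha]-\ell h\|e_i'\|.
$$
Therefore $\kappa(0,\alpha)\le2\ell\sum\|e_i'\|<\eps$, which proves $b)$.

\medskip
The variable $\xi$ can now be eliminated without losing the bound on the
degree.

\begin{prop}
Let $b\in\Z^r_{>0}$, and suppose that $u[0,\xi]\le\la b,\xi\ra$ for all
$\xi$. There is a weight $\psi$ on $S$ such that
$$
\psi(w)=\sup_{\xi\in\R^r_{>0}}\big(u[w,\xi]-\la b,\xi\ra\big)
$$
for all divisorial or trivial $w$ centered on $S^\circ$.
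\label{pr:leg}
\end{prop}

{\it Proof.} Let $\psi_m(w)$ be the same supremum for $u^{(m)}$. We have
$u^{(m)}\le u$ and $u^{(m)}\to u$, so $\psi_m(w)$ tends to the supremum for
$u$. It suffices to show that the $\psi_m$ are given on $S^\circ$ by
algebraic weights of a common degree.

Embed $X^\circ$ in an affine space. Write
$u^{(m)}(v)=p^{-1}\min_fv(f)$, where $f$ runs over finitely many polynomials
of degree at most $Cp$. Each derivation $\partial/\partial y_i$ raises the
degree by a bounded amount, so
$$
\deg f_\beta\le C(p+|\beta|),
$$
with $C$ independent of $m$. The ideal of $\cO(S^\circ)[y]$ generated by all
the terms $f_\beta y^\beta$ is generated by finitely many of them. Call these
$g_jy^{\beta_j}$. Then
$$
u^{(m)}[w,\xi]=p^{-1}\min_j\big(w(g_j)+\la\beta_j,\xi\ra\big).
$$
By linear programming duality,
$$
\psi_m(w)=\min_{\mu\in\Pi}\ \frac1p\sum_j\mu_j\,w(g_j),\qquad
\Pi=\Big\{\mu\ge0:\ \sum_j\mu_j=1,\ \sum_j\mu_j\beta_j\le pb\Big\}.
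$$
The rational polytope $\Pi$ does not depend on $w$. It is nonempty because
$\psi_m(0)$ is finite. Let $N$ be a common denominator of its vertices. Then
$Np\,\psi_m(w)$ is the value of $w$ on the ideal generated by the products
$\prod_jg_j^{N\mu_j}$, with $\mu$ a vertex. These products have degree at
most $C(1+|b|)Np$, as required.

\section{Resolution at the critical exponent}

\begin{theo}
Let $X$ be a smooth complex projective variety, $X^\circ$ a nonempty Zariski
open subset, $u$ a weight and $\fq$ a nonzero ideal. Suppose that
$u(v)\le A(v)+v(\fq)$ for all divisorial $v$ centered on $X^\circ$. Then for
every $\eps\in(0,1)$ there is a model $(Y,E)$ such that
\begin{equation}
A(v)+v(\fq)-u(v)\ge(1-\eps)\,A_{Y,E}(v)
\label{eq:main}
\end{equation}
for all $v\in\cV$ centered on $X^\circ$. In particular, every such $v$ for
which the left hand side vanishes belongs to $\QM(Y,E)$.
\label{th:main}
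\end{theo}

{\it Proof.} We use induction on $n=\dim X$. There is nothing to prove for
$n=0$. Write $\Phi(v)$ for the left hand side of (\ref{eq:main}).

By Proposition \ref{pr:weight}, we may replace $\fq$ with $\fq I^N$ and
assume that $X^\circ=X$ and $\Phi\ge0$ on $\cV$. By Proposition \ref{pr:log},
the conclusion is equivalent to the existence of a finite set $\cL$ of
logarithmic forms with
\begin{equation}
\Phi(v)\ge(1-\eps)\min_{\eta\in\cL}v(\eta).
\label{eq:forms}
\end{equation}
This statement is birational. We may replace $X$ with a model $X_1$ and $\fq$
with $\fq\cdot\cO_{X_1}(-K_{X_1/X})$, and so assume that $\fq$ is invertible.

By (ii) and homogeneity, it is enough to obtain (\ref{eq:forms}) for
divisorial $v$ with $A(v)=1$. The set $\{A\le1\}$ is compact, and enlarging
$\cL$ preserves (\ref{eq:forms}). So it suffices to treat those $v$ that are
close to a given $v_0$ with $A(v_0)\le1$. As $v\to v_0$ with $A(v)=1$, we have
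$$
\Phi(v)\to\Phi_0:=\Phi(v_0)+1-A(v_0),\qquad
A_{Y,E}(v)\to1-v_0(K_{Y/X}+E).
$$

Suppose first that $\Phi_0>0$. Then $(1-\eps)(1-A(v_0))<\Phi_0$. By the
definition of $A(v_0)$, some model satisfies
$(1-\eps)(1-v_0(K_{Y/X}+E))<\Phi_0$. Hence (\ref{eq:main}) holds near $v_0$
for this model, and Proposition \ref{pr:log} gives (\ref{eq:forms}).

Suppose now that $\Phi_0=0$. Then $A(v_0)=1$ and $\Phi(v_0)=0$. So $v_0$ is
nontrivial, and it is quasi-monomial by Proposition \ref{pr:qm}. Pass to the
model of Section 4, on which we still have $A(v)\le1$. It is enough to treat
the valuations centered on one of the finitely many sets $S^\circ$.

Let $q=\sum q_\beta y^\beta$ generate $\fq$ on the chart. Since the
$\alpha_i$ are linearly independent over $\Q$, this series has exactly one
term $q_0y^{\beta_0}$ of least $v_0$-value. Therefore
\begin{equation}
v(\fq)=w(q_0)+\la\beta_0,\xi\ra\qquad\mbox{for $v$ close to }v_0.
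\label{eq:q}
\end{equation}
Put $b=\beta_0+(1,\dots,1)$. Every circled valuation satisfies
$[w,\xi](q)\le w(q_0)+\la\beta_0,\xi\ra$. Together with $\Phi\ge0$ and
(\ref{eq:Acirc}), this gives
$$
u[w,\xi]-\la b,\xi\ra\le A_S(w)+w(q_0)\qquad\mbox{for all }w,\ \xi.
$$
Thus Proposition \ref{pr:leg} applies, and its weight satisfies
$\psi(w)\le A_S(w)+w(q_0)$ on $S^\circ$. Since $\dim S<n$, the induction
hypothesis gives a finite set $\cL_S$ of logarithmic forms on $S$ with
\begin{equation}
A_S(w)+w(q_0)-\psi(w)\ge(1-\eps)\min_{\eta\in\cL_S}w(\eta)
\label{eq:ind}
\end{equation}
for all divisorial or trivial $w$ centered on $S^\circ$.

Let $v$ be close to $v_0$. By (\ref{eq:q}), (\ref{eq:circ}), (\ref{eq:ind})
and Proposition \ref{pr:circ} $a)$,
\begin{eqnarray*}
\Phi(v)&=&A_S(w)+w(q_0)+\la b,\xi\ra+\delta(v)-u(v)\\
&\ge&A_S(w)+w(q_0)-\psi(w)+(1-\eps)\,\delta(v)\\
&\ge&(1-\eps)\min_{\eta\in\cL_S}
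v(\eta\wedge d\log y_1\wedge\dots\wedge d\log y_r).
\end{eqnarray*}

The forms in the last line are defined on $X'$, and we must replace them with
forms on $X$. If $\eta=d\log g_1\wedge\dots\wedge d\log g_{n-r}$, lift each
$g_i\in\C(S)^*$ to a unit $\tilde g_i$ of the local ring of $X$ along $S$.
Substituting $\tilde g_i$ for $g_i$ gives a logarithmic form on $X$. It
differs from the form on $X'$ by the factor
$$
J=\frac{\det(\partial\log\tilde g_i/\partial x_j)}
{\det(\partial\log g_i/\partial x_j)}.
$$
This function is regular at the generic point of $S^\circ$ in $X'$ and equals
$1$ on $S^\circ$. So $v_0(J-1)>0$, and $v(J)=0$ for $v$ close to $v_0$. This
proves (\ref{eq:forms}) near $v_0$.

The theorem is proved.

\medskip
{\it Remark.} By Proposition \ref{pr:log}, inequality (\ref{eq:main}) holds on
every model such that the finitely many functions defining $\cL$ are
invertible outside $E$. So we are free to blow up further and to enlarge $E$.

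\begin{cor}
Let $(Z,\Delta)$ be a complex quasi-projective klt pair, $\fq$ a nonzero
ideal and $\fa_\bullet$ a graded sequence of ideals such that
$$
c=\inf_v\frac{A_{Z,\Delta}(v)+v(\fq)}{v(\fa_\bullet)}<\infty.
$$
Assume that one of the following holds:
\begin{enumerate}
\item[1)] $\fa_1$ contains a power of the maximal ideal of a closed point;
\item[2)] $Z$ is projective, and the $\fa_m$ are the base ideals of a graded
linear series.
\end{enumerate}
Then all the valuations attaining the infimum belong to the skeleton of one
log resolution of $(Z,\Delta)$.
\label{cor:xz}
\end{cor}

{\it Proof.} Let $X$ be a resolution of a projective closure $\bar Z$ of $Z$,
and let $X^\circ$ be the preimage of $Z$. In both cases there is a line
bundle $L$ on $\bar Z$ such that every $\fa_m\otimes L^m$ is globally
generated. In case 1) this is because $\fa_m\supset\fm^{km}$ for a fixed $k$.
For valuations centered on $X^\circ$ we have
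$A_{Z,\Delta}(v)=A_X(v)+v(D_1)-v(D_2)$, where $D_1$ is an effective integral
divisor and $D_2$ is an effective $\Q$-divisor. Approximating $c$ by rational
numbers shows that $u(v)=c\,v(\fa_\bullet)+v(D_2)$ is a weight. Apply Theorem
\ref{th:main} to $u$ and $\fq\cdot\cO_X(-D_1)$.

\medskip
Now let $\vp\not\equiv-\infty$ be quasi-plurisubharmonic on $X$. Let $\vp_m$
be a function with the singularities of $\frac1m\log|\cJ(m\vp)|$, and put
$u_m(v)=v(\cJ(m\vp))/m$. We recall the following from \cite{D}, \cite{DEL},
\cite{BFJ} and \cite{JM2}. One has $\vp\le\vp_m+O(1)$, and
$e^{2m(\vp_m-\vp)}$ is integrable. The numbers $u_m(v)$ converge to their
supremum, which is $v(\vp)$ by definition. If $v$ is the index with positive
weights $a$ at a point $y$ of a model, then $v(\vp)=n(\vp\circ\pi,y,a)$.
Finally, by Nadel's theorem the $u_m$ are algebraic weights of a common
degree. Hence $v\mapsto v(\vp)$ is a weight.

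Given a model, let $\sigma$ be the canonical section of $\cO(E)$, with a
smooth metric. Consider the logarithmic volume form
$d\mu=|\sigma|^{-2}dV_Y$, and define a density $G$ by
$$
\pi^*\big(|\fq|^2e^{-2\vp}\,dV_X\big)=G\,d\mu.
$$

\begin{theo}
Suppose that $|\fq|^2e^{-2c\vp}$ is integrable on $X$ for $0<c<1$ and is not
integrable for $c>1$. Then nontrivial critical valuations exist, and for
every $p\in(1,\infty)$ there is a model $(Y,E)$ with the following
properties:
\begin{enumerate}
\item[a)] there are points $y^1,\dots,y^N\in Y$, with local coordinates, such
that every critical valuation is an index at some $y^j$ with weights
$a_k\ge0$;
\item[b)] the critical directions at $y^j$ form a closed convex cone, namely
the set where $n(\vp\circ\pi,y^j,a)$, extended by continuity to $a\ge0$,
equals a linear majorant with integer coefficients;
\item[c)] $\displaystyle\int_YG^p\,|\sigma|^{2\delta}\,d\mu<\infty$ for every
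$\delta>0$.
\end{enumerate}
\label{th:psh}
\end{theo}

{\it Proof.} Since $\vp\le\vp_m+O(1)$, the functions $|\fq|^2e^{-2c\vp_m}$ are
integrable for $c<1$. Hence $u_m(v)\le A(v)+v(\fq)$, and $\Phi\ge0$. Choose a
model by Theorem \ref{th:main} with $\eps=1/(2p)$. We may assume that
$\fq\cO_Y$ defines a divisor supported on $E$. After adding $n$ general very
ample divisors to $E$, every stratum contains a point where $n$ components
meet. Let $y^1,\dots,y^N$ be these points, with the equations of the
components as coordinates. This gives $a)$. On the cone at $y^j$, the
function $A(v)+v(\fq)$ is linear with integer coefficients. The function
$v(\vp)$ is a continuous concave minorant of it, and $b)$ follows.

To prove $c)$, let $J$ be the Jacobian of $\pi$, and let $G_m$ be the density
defined by $\vp_m$. The function $T=e^{2m(\vp_m-\vp)\circ\pi}|J|^2$ is
integrable on $Y$, and
$$
G^p|\sigma|^{2\delta-2}=B\,T^{p/m},\qquad
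B=G_m^p\,|\sigma|^{2\delta-2}\,|J|^{-2p/m}.
$$
By H\"older's inequality it suffices to have $B\in L^{m/(m-p)}$ for one
$m>p$. The function $B$ has algebraic singularities. So this holds if, for
every divisorial $v$, the number
$$
\Big(1-\frac pm\Big)A_Y(v)+p\big(v(\fq)+v(J)+v(E)-u_m(v)\big)
+(\delta-1)v(E)-\frac pm\,v(J)
$$
is positive. The expression multiplied by $p$ is at least
$\Phi(v)-A_{Y,E}(v)$, hence at least $-\eps A_{Y,E}(v)$. The whole number is
therefore at least
$$
\tfrac12A_{Y,E}(v)+\delta\,v(E)-\frac pm\,A_X(v)
\ge\min\{\tfrac12,\delta\}\,A_Y(v)-\frac pm\,A_X(v).
$$
Since $A_X\le CA_Y$, it is positive when $m$ is large.

Finally, suppose that no nontrivial valuation is critical. Then the
continuous function $1+v(\fq)-v(\vp)$ is positive on the compact set
$\{A\le1\}$. So $\Phi\ge c_0A$ for some $c_0>0$. For some $c>1$ we then have
$A(v)+v(\fq)-c\,v(\vp)\ge c_0A(v)/2$. The same use of H\"older's inequality,
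now on $X$, shows that $|\fq|^2e^{-2c\vp}$ is integrable. This contradicts
the hypothesis.

The theorem is proved.

\begin{cor}
Let $\vp$ be plurisubharmonic near $0\in\C^n$ and locally bounded outside
$0$. Let $\fq\subset\cO_0$ be a nonzero ideal for which the integrability
exponent at $0$ is $1$. Then (\ref{eq:intro}) holds for the valuations
centered at $0$, and the conclusions of Theorem \ref{th:psh} hold over a
neighbourhood of $0$.
\end{cor}

{\it Proof.} The function $\vp$ is bounded on a small spherical shell. On
this shell we glue it to a suitable function $C_1\log|z|+C_2$ by taking the
maximum. This gives a quasi-plurisubharmonic function on ${\bf P}^n$, after
subtracting $\frac{C_1}2\log(1+|z|^2)$, which is locally bounded outside $0$
and has the same singularity at $0$.

Choose $k$ with $\fm^k\subset\cJ(\vp)$, and apply the preceding results to
the algebraic ideal $\fq'=\fq+\fm^{k+1}$. It has the same exponent as $\fq$,
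and $v(\fq')\le v(\fq)$. Since $v(\vp)\le A(v)+k\,v(\fm)$, a nontrivial
valuation that is critical for $\fq'$ is centered at $0$ and has
$v(\fq')=v(\fq)$. So the two ideals have the same critical valuations.

\medskip
{\it Remarks.}

1. One cannot take $\eps=0$ in Theorem \ref{th:main}, even for $n=1$. This is
shown by $\vp=\log|z|+\sum_{j\ge1}2^{-j}\log|z-1/j|$ on the unit disk and
beyond, regarded as a singularity on ${\bf P}^1$: the value
$\Phi(\ord_{1/j})=1-2^{-j}$ is less than $1$ at infinitely many points.

2. Let $\vp$ be an arbitrary germ at $0$, or an arbitrary graded sequence.
For each $k$, the function $\min\{v(\vp),k\,v(\fm)\}$ is a weight, because an
ideal containing $\fm^{km}$ is generated in degree at most $km$. Apply
Theorem \ref{th:main} to this weight and to $\fq+\fm^k$, with $k$ large. It
follows that, for each $N$, the critical valuations with
$A(v)\le N\,v(\fm)$ lie in one skeleton.

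3. The bound $N$ in Remark 2 cannot be removed, so Corollary \ref{cor:xz}
fails for general graded sequences. In $\C^3$, with coordinates $(x,y,z)$,
put
$$
\hat p(x)=\sum_{i\ge1}i!\,x^i,\qquad p_j(x)=\sum_{1\le i<j}i!\,x^i,\qquad
F_j=z\,\big(xz(y-p_j(x))\big)^j.
$$
Let $\fa_m$ be generated by the products $F_{j_1}\cdots F_{j_k}$ with
$j_1+\dots+j_k=m$. Let $\vp=\log\sum_jc_j|F_j|^{1/j}$ on the unit polydisk,
where $c_j>0$ and $\sum_jc_j\,j!<\infty$. The threshold of $|F_j|^{1/j}$ is
$j/(j+1)$. Hence $\fa_\bullet$ and $\vp$ have threshold at least $1$.

Let $v_s$ be the index with weights $(1,s,s^2)$ in the coordinates
$(x,\,y-p_s(x),\,z)$. We have $v_s(y-p_j)\ge\min\{s,j\}$, and $s^2/j\ge s$
for $j\le s$. Therefore
$$
v_s(F_j)/j\ge1+s+s^2=A(v_s)\qquad\mbox{for all }j.
$$
The condition on the $c_j$ gives the same bound for $v_s(\vp)$. So both
thresholds equal $1$, and every $v_s$ is critical for $\fq=\cO$.

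Now any logarithmic form can be written as
$$
\eta=z^k\,\frac fg\,\frac{dx\wedge dy\wedge dz}{z},\qquad k\ge0,
$$
with $f$ and $g$ not divisible by $z$. The series $\hat p$ diverges, so
$g(x,\hat p(x),0)\ne0$. Thus $v_s(g)$ is constant for large $s$, and
$$
v_s(\eta)\ge1+s-v_s(g)\to\infty.
$$
By Proposition \ref{pr:log}, each skeleton contains only finitely many of the
$v_s$.

\medskip
In this example all the $v_s$ are indices in the formal coordinates
$(x,\,y-\hat p(x),\,z)$. We do not know whether (\ref{eq:intro}) holds for
every plurisubharmonic germ when modifications of
$\operatorname{Spec}\C[[z_1,\dots,z_n]]$ are allowed.

\end{document}
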